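\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage[margin=2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{\textbf{Density of Shilnikov Loops and of Robust Heterodimensional Cycles in Spiral Attractors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-1.5cm}

\noindent{\bf Abstract.} We prove a $C^\infty$ connecting lemma for the volume-hyperbolic spiral attractors of Turaev and Shilnikov. If the saddle index of the saddle-focus is less than $1/4$, then an arbitrarily $C^\infty$-small perturbation turns its unstable separatrices into homoclinic loops. In this range, it follows that the attractor contains a Newhouse wild set for an open and dense set of systems, and a robust heterodimensional cycle for an open and dense set of $\mathbb{Z}_2$-symmetric systems.

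\section{Introduction}

Hyperbolicity of a chaotic attractor can fail because of a homoclinic tangency, or because of a heterodimensional cycle, which links two hyperbolic sets whose unstable manifolds have different dimensions (indices). Both obstructions can be robust \cite{ne79,bd08,lt24}. Li and Turaev argued in \cite{lt17} that the second one should be regarded as the principal mechanism for flows of dimension four and higher. A natural place to test this view is the class of spiral attractors introduced by Turaev and Shilnikov \cite{ts98}. These are analogues of the Lorenz attractor in which the saddle is replaced by a saddle-focus, and the expansion of areas by the expansion of three-dimensional volumes.

The known theorems on tangencies and cycles in this class start from a homoclinic loop to the saddle-focus (a Shilnikov loop). Building on \cite{os87}, it was proved in \cite{ts98} that bifurcations of a loop put a Newhouse wild set into the attractor. Heterodimensional cycles were obtained from a symmetric pair of loops in \cite{lt17}, and from a codimension-three configuration of two loops in \cite{li17}. By \cite{lt24}, such cycles give rise to robust ones. All these results are local: they say nothing about systems which cannot be approximated by systems with a loop.

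It has been conjectured that loops are dense, so that no such systems exist (see \cite{gkt21}, where the question is traced back to \cite{ts98,ts08}). As noted in \cite{gkt21}, density in the $C^1$ topology follows from the connecting lemma of Hayashi \cite{ha97}, and \cite{ts08} gives a $C^{1+\varepsilon}$ version. For geometric Lorenz attractors a $C^r$ connecting lemma is available \cite{stw20}, but there the dynamics reduce to an expanding map of an interval. For a spiral attractor the reduced map is two-dimensional. It expands areas only, and it need not have any invariant cone field.

In this paper we prove that loops are $C^\infty$-dense whenever the saddle index $\rho$ of the saddle-focus is less than $1/4$ (Theorem \ref{thm:loops} in Section \ref{sec:2.1}). Nothing is assumed about the recurrence of the separatrices. We then show that, in the same range, robust heterodimensional cycles lie in the attractor for an open and dense set of all symmetric systems (Theorem \ref{thm:cycles} in Section \ref{sec:2.2}). Thus the phenomenon found in \cite{lt17} near a bifurcation surface is the typical state of these attractors.

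The range $\rho<1/4$ includes the four-dimensional Lorenz system studied in \cite{gkt21} (see Section \ref{sec:1.2}). It does not exhaust the range $\rho<1/2$ in which spiral attractors exist. For $1/4<\rho<1/2$ we obtain density only in a finite smoothness which depends on $\rho$, and the $C^\infty$ question remains open.

\subsection{Problem Setting}\label{sec:1.1}

We recall the model of \cite{ts98}. Let $X$ be a vector field in $\mathbb{R}^n$, $n\geqslant4$, with flow $X_t$ and an equilibrium $O$.

\medskip
(C1) The characteristic exponents of $O$ are $\gamma$, $-\lambda\pm i\omega$, $\alpha_1,\dots,\alpha_{n-3}$, where $\omega\neq0$ and $\mathrm{Re}\,\alpha_j<-\lambda<0<\gamma$. The saddle index $\rho=\lambda/\gamma$ is less than $1/2$.
\medskip

Let $(x,y,z)\in\mathbb{R}\times\mathbb{R}^2\times\mathbb{R}^{n-3}$ be coordinates corresponding to these three groups of exponents, and let $\Gamma^+$ and $\Gamma^-$ be the unstable separatrices which leave $O$ towards $x>0$ and $x<0$. Put
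$$\Pi=\{|x|\leqslant1,\ \|y\|=1,\ \|z\|\leqslant1\},$$
with coordinates $(x,\varphi,z)$, where $\varphi$ is the polar angle of $y$.

\medskip
(C2) The surface $\Pi$ is a cross-section. It meets $W^s_{loc}(O)$ along a graph $\Pi_0=\{x=h_0(\varphi,z)\}$, $|h_0|<1$, which is disjoint from the strong-stable manifold of $O$. The separatrices $\Gamma^\pm$, and all orbits which start in $\Pi\setminus\Pi_0$, arrive at the interior of $\Pi$.
\medskip

Denote by $\Pi_+$ and $\Pi_-$ the upper and lower components of $\Pi\setminus\Pi_0$, and by $T_\pm$ the restrictions of the Poincar\'e map $T$ to them. Let $P_1^\pm,P_2^\pm,\dots$ be the consecutive points of $\Gamma^\pm\cap\Pi$. The map $T_\pm$ extends continuously to $\Pi_\pm\cup\Pi_0$ by $T_\pm(\Pi_0)=P_1^\pm$. The separatrix $\Gamma^\pm$ is an \emph{$m$-round loop} if $P^\pm_m\in\Pi_0$. Let $D$ be the closure of the union of the forward orbits of $\Pi$, and let $D_\infty=\bigcap_{t\geqslant0}X_t(D)$.

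\medskip
(C3) (Volume-hyperbolicity) Over $D_\infty$ there is an invariant dominated splitting $N^{ss}\oplus N^c$ with $\dim N^c=3$. The flow contracts $N^{ss}$ exponentially and expands volumes in $N^c$ exponentially.
\medskip

Under (C3), strong-stable manifolds pass through all points attracted to $D_\infty$ (see \cite{hps77,ts98,am17}). Projecting them to $\Pi$ along the flow gives the strong-stable foliation of the cross-section.

\medskip
(C4) The leaves of this foliation are graphs of functions $z\mapsto(x,\varphi)$, $\|z\|\leqslant1$ (near the edges $x=\pm1$ they may stick out of $\Pi$). The surface $\Pi_0$ is a union of leaves. The map $T_\pm$ takes leaves into leaves, and it takes two different leaves of $\Pi_\pm\cup\Pi_0$ into the same leaf only if both lie in $\Pi_0$.
\medskip

We add one restriction to this model. It depends on the smoothness $r\in\{1,2,\dots,\infty\}$ in which perturbations are measured.

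\medskip
(C5) $\ \kappa_r:=2\rho+(2\rho)^2+\dots+(2\rho)^r<1$.
\medskip

For $r=1$ this is just $\rho<1/2$. For $r=2$ it reads $\rho<(\sqrt5-1)/4\approx0.309$. For $r=\infty$ it reads $\rho<1/4$, and then it holds for every $r$.

Conditions (C1)--(C5) persist under small perturbations. We denote by $\W^r$ the open set of $C^r$ systems they define, with the $C^r$ topology on a neighbourhood of $D$. (A reader who prefers not to check the openness may take the interior.) We denote by $\W^r_{\sym}$ the subset of systems which are invariant under the symmetry of \cite{lt17},
$$R:(x,y,z)\mapsto(-x,y,\mathcal{S}z),$$
where $\mathcal S\neq\mathrm{id}$ is a fixed diagonal matrix with entries $\pm1$.

\subsection{Examples}\label{sec:1.2}

A variation of the example in \cite{ts98} shows that every $\rho\in(0,1/2)$ occurs. Take a linear flow in the unit box in $\mathbb{R}^4$ with exponents $1$, $-\rho\pm i\omega$, $-2$, and attach two symmetric handles so that
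$$
\bar x=0.9\,\mathrm{sgn}(x)f(|x|)\cos(\varphi-\omega\ln|x|),\quad
\bar\varphi=3f(|x|)\sin(\varphi-\omega\ln|x|),\quad
\bar z=0.5\,\mathrm{sgn}(x)+\varepsilon zx^2 .
$$
Here $f(s)$ is a positive multiple of $s^\rho$ near zero, $f(1)\leqslant1$ and $(f^2)'\geqslant0.8$. The number $\varepsilon\neq0$ is small, and its sign is dictated by orientation. The leaves are the lines $(x,\varphi)=\mathrm{const}$. Each branch of the map $(x,\varphi)\mapsto(\bar x,\bar\varphi)$ is injective and multiplies areas by $2.7ff'\geqslant1.08$.

A concrete example is the system
\begin{equation}\label{eq:lorenz}
\dot x=\sigma(y-x),\qquad \dot y=x(\mathrm r-z)-y,\qquad \dot z=xy-bz+\mu w,\qquad \dot w=-bw-\mu z,
\end{equation}
whose symmetry $(x,y,z,w)\mapsto(-x,-y,z,w)$ is of the above type. It was checked numerically in \cite{gkt21} that \eqref{eq:lorenz} fits the model of \cite{ts98} at $\sigma=10$, $b=8/3$, $\mathrm r=25$, $\mu=7$. For these values $\lambda=8/3$ and $\gamma=(\sqrt{1081}-11)/2$, so $\rho\approx0.244<1/4$. Subject to that numerical verification, all our results apply to \eqref{eq:lorenz} with $r=\infty$.

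\section{Results}

\subsection{Density of homoclinic loops}\label{sec:2.1}

\begin{thm}\label{thm:loops}
Let $1\leqslant r\leqslant\infty$. Systems for which both $\Gamma^+$ and $\Gamma^-$ are homoclinic loops are dense in $\W^r$ and in $\W^r_{\sym}$. In particular, loops are $C^\infty$-dense among spiral attractors with $\rho<1/4$.
\end{thm}

The conjecture in \cite{gkt21} is phrased in terms of parameter values. We cannot treat the particular family \eqref{eq:lorenz}, but we obtain the statement for generic families.

\begin{cor}\label{cor:families}
For a residual set of $C^r$ families $X_\mu$, $\mu\in[0,1]$, in $\W^r$ or in $\W^r_{\sym}$, the values of $\mu$ for which $\Gamma^+$ is a homoclinic loop are dense in $[0,1]$.
\end{cor}

Let us explain the idea of the proof. Place a two-dimensional disc of radius $\delta$ across $\Gamma^+$, close to $O$. Since areas grow, the disc contains two points whose orbits eventually fall on different sides of $\Pi_0$. If a small perturbation can send $\Gamma^+$ along either one of these orbits, then a loop exists for some system between the two perturbations. The difficulty, as in every connecting lemma, is that the orbits come back to the place where the perturbation is made.

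We do not try to avoid these returns. We let the perturbation vanish at each of them. An orbit which crosses $\Pi$ at distance $|x|$ from $\Pi_0$ comes back at distance about $|x|^\rho$ from the separatrix. Vanishing there multiplies the norm of the perturbation by at most $|x|^{-\rho}$, however large $r$ is (Lemma \ref{lem:interp}). So the disc of displacements we can afford loses a factor $|x|^{2\rho}$ in area. The same passage near $O$ multiplies areas by $|x|^{2\rho-1}$. The net factor $|x|^{4\rho-1}$ is large when $\rho<1/4$. Lemma \ref{lem:two} turns this balance into a choice of the two orbits.

\subsection{Robust heterodimensional cycles in the attractor}\label{sec:2.2}

An $\varepsilon$-orbit is a finite sequence of orbit segments, each of duration greater than $1$, with jumps smaller than $\varepsilon$ at their ends. A point is \emph{accessible} from $O$ if it can be reached from $O$ by an $\varepsilon$-orbit for every $\varepsilon>0$. The \emph{attractor} $\mathcal A$ is the set of all such points. By \cite{ts98}, it is the only chain-transitive, completely stable set in $D$.

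Two hyperbolic basic sets $\Lambda_1$ and $\Lambda_2$ of different indices form a \emph{robust heterodimensional cycle} if
$$W^u(\Lambda_1)\cap W^s(\Lambda_2)\neq\emptyset\quad\mbox{and}\quad W^u(\Lambda_2)\cap W^s(\Lambda_1)\neq\emptyset,$$
and the same holds for their continuations in every $C^1$-close system.

\begin{thm}\label{thm:cycles}
Let $1\leqslant r\leqslant\infty$. For an open and dense set of systems in $\W^r_{\sym}$, the attractor $\mathcal A$ contains a robust heterodimensional cycle between basic sets of indices $2$ and $3$, together with their unstable manifolds.
\end{thm}

Theorem \ref{thm:loops} makes the bifurcation results of \cite{lt17,lt24} available near every system. The remaining work is to keep the cycle inside the attractor for an open set of systems (Lemma \ref{lem:inside}). We do not know whether Theorem \ref{thm:cycles} holds without the symmetry.

No symmetry is needed for tangencies. Recall that a \emph{wild set} is a hyperbolic basic set whose stable and unstable manifolds are tangent for the given system and for all close ones.

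\begin{cor}\label{cor:wild}
Let $4\leqslant r\leqslant\infty$. For an open and dense set of systems in $\W^r$, and also in $\W^r_{\sym}$, the attractor $\mathcal A$ contains a wild set.
\end{cor}

\section{Proof of Theorem \ref{thm:loops}}\label{sec:3}

We first estimate the growth of areas along orbits which start near $\Gamma^+$. Then we select two such orbits which are separated by $\Pi_0$ and do not come too close to it. Finally, we send the separatrix along each of them by a small perturbation.

Systems of class $C^\infty$ are dense in $\W^r$ and in $\W^r_{\sym}$, so we assume that $X$ is $C^\infty$. All our perturbations will be $C^\infty$ too. It is therefore enough to make them $C^r$-small for a given finite $r$ with $\kappa_r<1$, and we fix such an $r$. The letters $c$ and $C$, with or without subscripts, denote positive constants which depend neither on the orbit, nor on the number of iterations, nor on the radius $\delta$ introduced below.

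\subsection{Estimates for the Poincar\'e map}\label{sec:3.1}

On $\Pi$ we replace $x$ by $(x-h_0)/2$, so that $\Pi_0=\{x=0\}$ and $|x|\leqslant1$. The return time of a point $p=(x,\varphi,z)$ is
\begin{equation}\label{eq:time}
\tau(p)=\gamma^{-1}\ln(1/|x|)+O(1).
\end{equation}

Take points $M^\pm\in\Gamma^\pm\cap W^u_{loc}(O)$ near $O$, and small cross-sections $\Sigma^\pm$ through them. On $\Sigma^\pm$ we use coordinates $w=(w_c,w_s)\in\mathbb{C}\times\mathbb{R}^{n-3}$ centred at $M^\pm$, such that the plane $\{w_s=0\}$ is tangent to $N^c$ at $M^\pm$. If $X$ is symmetric, we take $\Sigma^-=R\Sigma^+$ and carry the coordinates over by $R$.

Between $p\in\Pi_\pm$ and $T(p)$, an orbit meets $\Sigma^+\cup\Sigma^-$ at most once. This happens on $\Sigma^\pm$, and only for small $|x|$. After a linear change of $w_c$, the point of intersection is given by the standard formula (see \cite[Chapter 13]{sstc2} or \cite[Section 3.1]{lt17})
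\begin{equation}\label{eq:local}
w_c=|x|^\rho\left(\psi_\pm(\varphi,z)\,e^{i\Omega\ln(1/|x|)}+o(1)\right),\qquad w_s=o(|x|^\rho).
\end{equation}
Here $\Omega=\omega/\gamma$, and the continuous functions $\psi_\pm$ do not vanish because $\Pi_0$ misses the strong-stable manifold of $O$. In particular,
\begin{equation}\label{eq:dist}
\|w\|\geqslant c|x|^\rho .
\end{equation}

Let $\pr$ be the projection along the strong-stable leaves onto the annulus $\{z=0\}$. We use two standard properties of the foliation.

\medskip
(F1) The quantity $|x|$ changes by at most a bounded factor along a leaf (cf.\ \cite[Lemma 2]{lt17}). Indeed, the orbits of two points of a leaf approach each other exponentially after a bounded time shift. Hence their return times differ by a bounded amount, and \eqref{eq:time} applies.

(F2) (Absolute continuity, see \cite{an67,ts98}.) Let $E$ be a measurable subset of a smooth two-dimensional surface in $\Pi$ whose angle with the leaves is bounded from below. If $\pr$ is injective on $E$, then $\area E\leqslant C\area\pr(E)$, where $C$ depends only on the system and on the bound for the angle.
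\medskip

For small $\delta$, let $\Delta_\delta=\{|w_c|\leqslant\delta,\ w_s=0\}\subset\Sigma^+$. For $a\in\Delta_\delta$, let $p_1(a),p_2(a),\dots$ be the consecutive intersections of the forward orbit of $a$ with $\Pi$, and let $x_k(a)$ be the $x$-coordinate of $p_k(a)$. The map $p_k$ is defined and smooth where $x_1,\dots,x_{k-1}$ are non-zero. Denote by $J_k(a)$ the factor by which it multiplies two-dimensional areas at $a$.

\begin{lem}\label{lem:area}
The following estimates hold for all small $\delta$.
\begin{itemize}
\item[(i)] We have $J_1\geqslant c$ and $J_{k+j}\geqslant cq^jJ_k$ for some $q>1$. The constants $c$ and $q$ can be taken the same for all systems $C^1$-close to $X$.
\item[(ii)] For every $\theta\in(0,1)$ there is $c_\theta>0$ such that $J_{k+1}\geqslant c_\theta|x_k|^{-\theta(1-2\rho)}J_k$.
\item[(iii)] If $\pr\circ p_k$ is defined and injective on a measurable set $G\subset\Delta_\delta$, then
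$$\int_{G\cap\{|x_k|\leqslant\varepsilon\}}J_k(a)\,da\leqslant C\varepsilon\qquad\mbox{for all }\ \varepsilon\in(0,1].$$
\end{itemize}
\end{lem}

\noindent{\it Proof.} The three-dimensional plane spanned by $\Delta_\delta$ and the vector field at $a$ is close to $N^c(M^+)$. By domination, its forward images stay in a narrow cone field around $N^c$, defined on a forward-invariant neighbourhood of $D_\infty$. By (C3), volumes in such planes grow exponentially. These statements are uniform for $C^1$-close systems.

The planes in question intersect $\Pi$ along the tangent planes of the surfaces $p_k(\Delta_\delta)$. Since the vector field is transverse to $\Pi$, the ratio $J_{k+j}/J_k$ equals the expansion of volume between $p_k$ and $p_{k+j}$, up to a factor bounded away from zero and infinity. The return times are bounded from below, and (i) follows.

The rate of growth of volume is a continuous function of the point and the plane, and it equals $\gamma-2\lambda$ at $N^c(O)$. Between $p_k$ and $p_{k+1}$, except for a bounded time, the orbit is as close as we wish to $O$ and the plane is as close as we wish to $N^c(O)$. Together with \eqref{eq:time}, this gives (ii).

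The surfaces $p_k(\Delta_\delta)$ are uniformly transverse to the leaves. By (F2), the integral in (iii) is at most $C\area\pr\{|x|\leqslant\varepsilon\}$. This is $O(\varepsilon)$ by (F1). \qed

\subsection{Two orbits separated by $\Pi_0$}

\begin{lem}\label{lem:two}
Fix $\kappa\in(\kappa_r,1)$. For every small $\delta$ there exist points $a^+,a^-\in\Delta_\delta$ and an integer $m\geqslant1$ such that
$$x_m(a^+)>0>x_m(a^-),$$
and such that, for $a=a^\pm$ and any indices $1\leqslant k_1<\dots<k_j\leqslant m$ with $j\leqslant r$,
\begin{equation}\label{eq:product}
|x_{k_1}(a)|^\rho\cdots|x_{k_j}(a)|^\rho\geqslant c\,\delta^{\kappa}.
\end{equation}
\end{lem}

\noindent{\it Proof.} Put $\theta=\kappa_r/\kappa<1$ and $\ell_k=\ln(1/|x_k|)\geqslant0$. Define
$$
H_k=\ell_k+(1-2\rho)\max_I\sum_{i\in I}\ell_i,
$$
where $I$ runs over the subsets of $\{1,\dots,k-1\}$ with at most $r-1$ elements. Take a subset $I$ which gives the maximum. Apply Lemma \ref{lem:area}(ii) at the steps $i\in I$, and Lemma \ref{lem:area}(i) on the remaining stretches of the orbit, of which there are at most $r$. We get $J_k\geqslant c_1q^ke^{\theta(H_k-\ell_k)}$, that is,
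\begin{equation}\label{eq:H}
e^{\theta H_k}\leqslant c_1^{-1}q^{-k}J_k\,|x_k|^{-\theta}.
\end{equation}

Suppose that $\pr\circ p_k$ is defined and injective on a measurable set $G$. By Lemma \ref{lem:area}(iii), we have $x_k\neq0$ almost everywhere on $G$. Summing the same estimate over the dyadic ranges of $|x_k|$, and using $\theta<1$, we see that $\int_GJ_k|x_k|^{-\theta}da$ is bounded by a constant. So \eqref{eq:H} yields
\begin{equation}\label{eq:moment}
\int_Ge^{\theta H_k}\,da\leqslant C_1q^{-k}.
\end{equation}

Define $L$ by
\begin{equation}\label{eq:L}
e^{\theta L}=\frac{C_1}{q-1}\,\delta^{-2}.
\end{equation}
Let $G_0=\Delta_\delta$, and let $G_k$ be the set of points of $G_{k-1}$ at which $x_k\neq0$ and $H_k\leqslant L$. We claim that $\pr\circ p_k$ fails to be injective on $G_{k-1}$ for some $k$. Otherwise \eqref{eq:moment} holds with $G=G_{k-1}$ for every $k$. Since $H_k\geqslant0$, this gives
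$$
\area G_{k-1}\leqslant C_1q^{-k}\qquad\mbox{and}\qquad\area(G_{k-1}\setminus G_k)\leqslant C_1q^{-k}e^{-\theta L}.
$$
By the first inequality, $\bigcap_kG_k$ has zero area. Summing the second one over $k\geqslant1$ and using \eqref{eq:L}, we obtain $\pi\delta^2=\area\Delta_\delta\leqslant\delta^2$. This contradiction proves the claim.

Let $m+1$ be the first $k$ for which injectivity fails. We have $m\geqslant1$, because the small disc $p_1(\Delta_\delta)$ is transverse to the leaves and meets each of them at most once. There are two different points $a^\pm\in G_m$ for which $p_{m+1}(a^+)$ and $p_{m+1}(a^-)$ lie in one leaf. By the choice of $m$, the points $p_m(a^+)$ and $p_m(a^-)$ lie in different leaves, and neither is in $\Pi_0$. By (C4), they are on opposite sides of $\Pi_0$. We label them so that $x_m(a^+)>0>x_m(a^-)$.

It remains to check \eqref{eq:product} for $a\in G_m$. Put $S_0=0$ and $S_i=\ell_{k_1}+\dots+\ell_{k_i}$. The inequality $H_{k_i}\leqslant L$ implies $(S_i-S_{i-1})+(1-2\rho)S_{i-1}\leqslant L$, that is,
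$$S_i\leqslant L+2\rho S_{i-1}.$$
Hence $\rho S_j\leqslant\rho L\,(1+2\rho+\dots+(2\rho)^{r-1})=\kappa_rL/2$. The left-hand side of \eqref{eq:product} equals $e^{-\rho S_j}$, and by \eqref{eq:L} we have $e^{-\kappa_rL/2}=c\,\delta^{\kappa_r/\theta}=c\,\delta^\kappa$. \qed

\subsection{An interpolation lemma}

The use of interpolation polynomials to move one point of an orbit while keeping the others fixed is borrowed from Kaloshin and Hunt \cite{kh07}. We need a version whose bound does not depend on the number of points.

\begin{lem}\label{lem:interp}
Let $0<s_*\leqslant1$, and let $w_1,\dots,w_N\in\mathbb{R}^{n-1}$ satisfy $0<\|w_1\|\leqslant\dots\leqslant\|w_N\|$. Put $s_i=\min(\|w_i\|,s_*)$ for $i\leqslant N$, and $s_i=s_*$ for $i>N$. Then there is a $C^\infty$ function $h$ supported in $\{\|w\|\leqslant s_*\}$ such that
$$h(0)=1,\qquad h(w_1)=\dots=h(w_N)=0,\qquad\|h\|_{C^r}\leqslant\frac{C}{s_1s_2\cdots s_r},$$
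where $C$ depends only on $r$ and $n$.
\end{lem}

\noindent{\it Proof.} Fix a $C^\infty$ function $\chi$ with $\chi(0)=1$ and $\chi(u)=0$ for $\|u\|\geqslant1$. Set
$$
h(w)=\chi\Big(\frac{w}{s_r}\Big)\prod_{i:\ \|w_i\|<s_r}\Big(1-\frac{\langle w,w_i\rangle}{\|w_i\|^2}\Big).
$$
This function has the required support and values. Only indices $i<r$ occur in the product. In the variable $u=w/s_r$, the $i$-th factor is affine, and its $C^r$ norm on the unit ball is at most $Cs_r/s_i$. So the function $u\mapsto h(s_ru)$ has $C^r$ norm at most $C\prod_{i<r}(s_r/s_i)$. Returning to the variable $w$ multiplies this bound by at most $s_r^{-r}$. \qed

\subsection{Creation of the loops}\label{sec:3.4}

\begin{lem}\label{lem:perturb}
Let $a=a^\pm$ and $m$ be given by Lemma \ref{lem:two}. There is a $C^\infty$ system $X^a$ such that $\|X^a-X\|_{C^r}\leqslant C\delta^{1-\kappa}$, and the first $m$ intersections of its separatrix $\Gamma^+$ with $\Pi$ are $p_1(a),\dots,p_m(a)$. It differs from $X$ only in a prescribed neighbourhood of $M^+$. If $X$ is symmetric, then $X^a$ can instead be taken symmetric, differing from $X$ only near $M^+$ and $M^-$.
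\end{lem}

\noindent{\it Proof.} Take a flow box $\{X_t(w): 0\leqslant t\leqslant t_*,\ w\in\Sigma^+,\ \|w\|\leqslant2s_*\}$ inside the prescribed neighbourhood, and away from $\Pi$ and $W^s_{loc}(O)$. In the coordinates $(t,w)$ we have $X=\partial_t$.

List the coordinates $w_i$ of all intersections of $\Sigma^+\cup\Sigma^-$ with the orbit of $a$ between $p_1(a)$ and $p_m(a)$. Different intersections belong to different returns to $\Pi$. Hence \eqref{eq:dist} and \eqref{eq:product} give $s_1\cdots s_r\geqslant c\,\delta^\kappa$, in the notation of Lemma \ref{lem:interp}. Let $h$ be the function from that lemma, and put $V(w)=h(w)\,a$. As $\|a\|\leqslant\delta$, we have
$$V(0)=a,\qquad V(w_i)=0,\qquad\|V\|_{C^r}\leqslant C\delta^{1-\kappa}.$$

Fix a smooth function $\zeta(t)$ which equals $0$ near $t=0$ and $1$ near $t=t_*$. For small $\delta$, the map $\Phi(t,w)=(t,\,w+\zeta(t)V(w))$ is a diffeomorphism of the box. Define $X^a=\Phi_*\partial_t$ in the box and $X^a=X$ outside it. This vector field is smooth, and $\|X^a-X\|_{C^r}\leqslant C\|V\|_{C^r}$. An orbit of $X^a$ which enters the box at $(0,w)$ leaves it at $(t_*,w+V(w))$. In the symmetric case we make the symmetric change in the image of the box under $R$.

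The separatrix enters the box at $w=0$, so it leaves the box on the $X$-orbit of $a$. Each later entry into a box, up to the point $p_m(a)$, takes place at one of the points $w_i$, where $V$ vanishes. So the separatrix follows the $X$-orbit of $a$ as far as $p_m(a)$. \qed

\medskip
We can now finish the proof of Theorem \ref{thm:loops}. Let us call two systems \emph{separated at length $m$} if, for both of them, the points $P_1^+,\dots,P_m^+$ lie outside $\Pi_0$, and the two sequences of sides on which these points lie are different. On any path joining two separated systems, there is a system for which $\Gamma^+$ is a loop. Indeed, otherwise we find by induction on $k\leqslant m$ that $P_k^+$ varies continuously along the path and stays on one side of $\Pi_0$.

By Lemmas \ref{lem:two} and \ref{lem:perturb}, the systems $X^{a^+}$ and $X^{a^-}$ are separated. Since $\kappa<1$, both tend to $X$ in $C^r$ as $\delta\to0$. The straight segment between them therefore contains a system arbitrarily close to $X$ for which $\Gamma^+$ is a loop.

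In the symmetric case this system is symmetric, so $\Gamma^-$ is a loop as well. In the general case we repeat the argument for $\Gamma^-$. We use a neighbourhood of $M^-$ which is disjoint from the loop $\Gamma^+$, so this loop is preserved. The theorem is proved.

\subsection{Proofs of Corollaries \ref{cor:families} and \ref{cor:wild}}

\noindent{\it Proof of Corollary \ref{cor:families}.} Fix rational numbers $\mu_0\neq\mu_1$ in $[0,1]$. The families for which $X_{\mu_0}$ and $X_{\mu_1}$ are separated form an open set, and each of them has a loop at some $\mu$ between $\mu_0$ and $\mu_1$. It suffices to show that this set is dense.

Take a $C^\infty$ family. By Section \ref{sec:3.4}, arbitrarily close to $X_{\mu_i}$ there are two systems $Y_i$ and $Y_i'$ separated at some length $m_i$ $(i=0,1)$. Suppose that $m_0\leqslant m_1$; the other case is the same. Then $Y_1$ is separated from at least one of $Y_0$ and $Y_0'$. We insert the resulting separated pair into the family at $\mu_0$ and $\mu_1$, using fixed bump functions of $\mu$ with disjoint supports. This is an arbitrarily small perturbation of the family. \qed

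\medskip
\noindent{\it Proof of Corollary \ref{cor:wild}.} We use the main theorem of \cite{ts98} (see also \cite[Section 4]{sh02}). It concerns a one-parameter family $X_\mu$ of $C^r$ systems, $r\geqslant4$, satisfying (C1)--(C4), in which a homoclinic loop exists at $\mu=0$ and splits with non-zero velocity. It asserts that there are arbitrarily small $\mu$ such that the attractor of every system $C^r$-close to $X_\mu$ contains a wild set.

By Theorem \ref{thm:loops}, smooth systems with a loop are dense. Each of them can be included in such a family by a perturbation supported near $M^+$, or near $M^+$ and $M^-$ if the symmetry is to be kept. \qed

\section{Proof of Theorem \ref{thm:cycles}}

We first state the local results which turn a pair of loops into a robust cycle. Then we show that one of the periodic orbits involved stays in the attractor under all small symmetric perturbations.

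\subsection{Cycles near a symmetric pair of loops}\label{sec:4.1}

Let $X\in\W^r_{\sym}$ be a $C^\infty$ system for which $\Gamma^\pm$ are $m$-round loops. By (C3), the loops satisfy the non-degeneracy condition of \cite{lt17}. We use three known results. The numbering in \cite{lt17} is that of the arXiv version.

\medskip
(A) (\cite{sh70}; see \cite[Lemma 6 and the proof of Lemma 3]{lt17}.) For all large $k$ there is a hyperbolic periodic orbit $L_k$ of index $2$ which goes once along the loop $\Gamma^+$. In a fixed neighbourhood $\Pi'\subset\Pi$ of $P_m^+$, its stable manifold contains a graph $x=g_k(\varphi,z)$ which cuts across $\Pi'$, and $g_k\to0$ uniformly. Let $\xi_k$ be the $x$-coordinate of $L_k\cap\Pi'$. The unstable multiplier of $L_k$ is asymptotic to $(-1)^kB_1\xi_k^{\rho-1}$, and the leading stable one to $(-1)^kB_2\xi_k^{\rho}$, where $B_1,B_2\neq0$ are real constants. The other multipliers are $o(\xi_k^\rho)$.

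\medskip
(B) (\cite[Theorem 1 and Sections 3.2--3.5]{lt17}.) Fix any sufficiently large $k$. Arbitrarily close to $X$ there is a smooth symmetric system with a heterodimensional cycle between the continuation of $L_k$ and a periodic orbit $L'$ of index $3$. The orbit $L'$ lies in a small neighbourhood of a loop formed by $\Gamma^-$.

\medskip
Each of the orbits $L_k$ and $L'$ passes near only one of the points $M^\pm$. So neither is $R$-invariant, and the cycle is disjoint from its image under $R$.

\medskip
(C) (Local stabilization, \cite[Section 1.1]{lt24}.) Let a $C^\infty$ system have a heterodimensional cycle between periodic orbits $L$ and $L'$, where the index of $L'$ exceeds that of $L$ by one. Suppose that the leading stable multiplier of $L$ is simple and negative. Then, for any neighbourhood $U$ of the cycle, an arbitrarily $C^\infty$-small perturbation creates in $U$ a robust heterodimensional cycle between basic sets which contain the continuations of $L$ and $L'$.

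\medskip
In \cite{lt24} this is proved for every non-degenerate cycle which is not of type I. Non-degeneracy is achieved by an arbitrarily small perturbation, and a cycle of type I has positive central multipliers.

\subsection{The orbits $L_k$ stay in the attractor}

The second step of the next proof adapts the argument by which the number of components of $\mathcal A\cap\Pi$ is bounded in \cite{ts98}. That bound is used for a similar purpose in \cite[Section 4]{lt17}.

\begin{lem}\label{lem:inside}
For every $X_0\in\W^r_{\sym}$ there are a neighbourhood $\mathcal V\subset\W^r_{\sym}$ and an integer $N$ with the following property. Let $X\in\mathcal V$ be a $C^\infty$ system with $m$-round loops, where $m>N$. Then, for each sufficiently large $k$, the continuation of $L_k$ lies in the attractor of every symmetric system close enough to $X$.
\end{lem}

\noindent{\it Proof.} Choose $\mathcal V$ so that Lemma \ref{lem:area}(i) holds in $\mathcal V$ with common constants $c$ and $q$, and choose $N$ with $cq^N\geqslant4$. Since $m>N$, there is $d>0$ such that
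\begin{equation}\label{eq:far}
|x(P_i^\pm)|>d\qquad\mbox{for }\ i=1,\dots,N.
\end{equation}
This inequality persists for all systems $X'$ close to $X$. We use the coordinate $x$ of the system $X$ for all of them.

The map $T_\pm$ is injective on $\Pi_\pm$ and collapses $\Pi_0$, which is a deformation retract of $\Pi_\pm\cup\Pi_0$, to a point. Hence $\varphi$ lifts to a continuous real function on the compact set $T_\pm(\Pi_\pm\cup\Pi_0)$. The oscillation of this function is bounded by some $K$, uniformly for $X'$ close to $X$.

\medskip
\emph{Step 1: a path which crosses a certain layer meets $W^s(L_k)$.} By \eqref{eq:local}, for the system $X$ and $p=(x,\varphi,z)$ with small $x>0$, we have
\begin{equation}\label{eq:return}
x(T^mp)=x^\rho\Big(\mathrm{Re}\big(b\,\psi_+(\varphi,z)e^{i\Omega\ln(1/x)}\big)+o(1)\Big),\qquad b\in\mathbb{C}.
\end{equation}
Here $b\neq0$. Indeed, the image of the plane $\{w_s=0\}$ at $P_m^+$ is transverse to the leaf through $P_m^+$, and this leaf lies in $\Pi_0$.

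Put $b_0=\min|b\psi_+|$. Choose $\varepsilon_1<d$ so small that, for $0<x\leqslant\varepsilon_1$, the point $T^mp$ lies in the interior of $\Pi'$ and the term $o(1)$ in \eqref{eq:return} is less than $b_0/2$ in absolute value. Let $K'$ bound the change of $\arg\psi_+$ along paths on which $\varphi$ oscillates by at most $K$. Choose $\varepsilon_2>0$ with $|\Omega|\ln(\varepsilon_1/\varepsilon_2)>2\pi+K'$, and put $\beta=b_0\varepsilon_2^\rho/2$.

By a \emph{crossing} we mean a path in the layer $\{\varepsilon_2\leqslant x\leqslant\varepsilon_1\}$ which joins its two faces and on which $\varphi$ oscillates by at most $K$. Along a crossing, the argument of the complex number in \eqref{eq:return} changes by more than $2\pi$. So $x\circ T^m$ takes a value above $\beta$ and a value below $-\beta$.

Fix $k$ so large that $|g_k|<\beta/4$. The layer is compact and disjoint from $\Pi_0$, so $T^m$ depends continuously on the system there. Hence, for every $X'$ close enough to $X$, the image of every crossing under $T^m$ meets the continuation $W$ of the graph $x=g_k(\varphi,z)$. The set $W$ is a compact piece of $W^s(L_k)$.

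\medskip
\emph{Step 2: orbits which start near the separatrices form a crossing.} Let $X'$ be a $C^\infty$ symmetric system close to $X$. In this step $T$, $\Pi_0$, $\Pi_\pm$, $P_i^\pm$, $M^\pm$ and $\Delta_\delta$ refer to $X'$. Fix a small $\delta$, and define sets $E_j\subset\Pi$ as follows. Put $E_1=p_1(\Delta_\delta)$. If $E_j\cap\Pi_0=\emptyset$, put $E_{j+1}=T(E_j)$. Otherwise we say that $j$ is a \emph{cut}. In this case we choose a sign $\sigma$ for which $E_j\cap\Pi_\sigma$ carries at least half of the area of $E_j$, and put
$$E_{j+1}=T(E_j\cap\Pi_\sigma)\cup\{P_1^\sigma\}.$$
Such a sign exists because $E_j\cap\Pi_0$ has zero area.

Every $E_j$ is path-connected. Indeed, at a cut, $E_{j+1}$ is the image of $E_j$ under the continuous map which equals $T_\sigma$ on $\Pi_\sigma$ and $P_1^\sigma$ elsewhere. Apart from finitely many points of the separatrices, $E_j$ is the image under $p_j$ of a set of points of $\Delta_\delta$ which have visited the same sequence of sides. By (C4), the map $\pr\circ p_j$ is injective on this set. So the areas of the sets $E_j$ are bounded, by Lemma \ref{lem:area}(iii).

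By Lemma \ref{lem:area}(i), there must then be infinitely many cuts. If $j$ and $j+i$ are consecutive cuts and $i>N$, then
$$\area E_{j+i}\geqslant\tfrac12cq^i\area E_j\geqslant2\area E_j .$$
Therefore $i\leqslant N$ for some pair of consecutive cuts. The set $E_{j+i}$ then meets $\Pi_0$ and contains $P_i^\sigma$. We may assume that $|x|<\varepsilon_2$ on $\Pi_0$. By \eqref{eq:far}, the set $E_{j+i}$ contains a path from $\{|x|<\varepsilon_2\}$ to $\{|x|>d\}$. This path lies in the image of $T_+$ or of $T_-$, so $\varphi$ oscillates along it by at most $K$. Consequently, either this path or its image under $R$ contains a crossing.

\medskip
\emph{Step 3: conclusion.} By Steps 1 and 2, for every small $\delta$ the set $W$ contains a point which lies on a separatrix or on the forward orbit of a point of $\Delta_\delta\cup R\Delta_\delta$. Any limit of these points as $\delta\to0$ belongs to $W$ and is accessible from $O$. Since the attractor is closed and invariant, it contains $L_k$.

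If $X'$ is only $C^r$, we approximate it by $C^\infty$ symmetric systems. Their $\varepsilon$-orbits, subdivided into segments of duration at most $3$, are eventually $2\varepsilon$-orbits of $X'$. So $L_k$ is accessible from $O$ for $X'$ too. \qed

\subsection{End of the proof}

It is enough to find, in any neighbourhood of a given $X_0\in\W^r_{\sym}$, a non-empty open set of systems with the required property. Take $\mathcal V$ and $N$ from Lemma \ref{lem:inside}. All perturbations below are symmetric, $C^\infty$ and as small as we wish.

First make the system $C^\infty$. By splitting loops at most $N$ times, we arrange that $P_1^\pm,\dots,P_N^\pm$ lie outside $\Pi_0$. This is an open condition, so Theorem \ref{thm:loops} gives a nearby system $X\in\mathcal V$ whose loops have $m>N$ rounds.

Choose $k$ so large that (B) and Lemma \ref{lem:inside} apply. By (A), we can choose its parity so that the leading stable multiplier of $L_k$ is negative. Let $\mathcal U\subset\W^r_{\sym}$ be a small neighbourhood of $X$ in which this multiplier stays simple and negative, and $L_k$ stays in the attractor. By (B), some $X'\in\mathcal U$ has a heterodimensional cycle between $L_k$ and an orbit $L'$ of index $3$.

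Take neighbourhoods $U\Subset U'$ of this cycle such that $U'\cap RU'=\emptyset$. By (C), there is a system $Y$, arbitrarily close to $X'$ but possibly not symmetric, which has in $U$ a robust cycle between basic sets $\Lambda_1\supset L_k$ and $\Lambda_2\supset L'$. Multiply $Y-X'$ by a fixed bump function which equals $1$ on $U$ and is supported in $U'$. Add this vector field and its image under $R$ to $X'$. The resulting system $X''$ belongs to $\mathcal U$ and coincides with $Y$ in $U$, so it has the same robust cycle.

For every symmetric system near $X''$ the cycle persists, and $L_k\subset\mathcal A$. All points of $\Lambda_1$, of $\Lambda_2$ and of their unstable manifolds can be reached from $L_k$ by $\varepsilon$-orbits, for every $\varepsilon>0$. Hence they lie in $\mathcal A$. The theorem is proved.

\end{document}
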